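\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PU}{{\rm PU}(2,1)}
\newcommand{\SU}{{\rm SU}(2,1)}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\begin{document}

\title[A hyperbolic three-manifold with no spherical CR structure]
{A closed hyperbolic three-manifold\\ with no spherical CR structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Statement of the Results}
\label{statement}

\begin{Theorem}
\label{main}
Let $W$ be the Weeks manifold, that is, the closed orientable hyperbolic $3$-manifold of smallest volume, whose fundamental group is:
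\begin{equation}
\label{weeks-group}
\pi_1(W)=\big\langle\,x,y\ \big\vert\
xyxyxy^{-1}x^2y^{-1},\ \ yxyxyx^{-1}y^2x^{-1}\,\big\rangle .
\end{equation}
Then (algebraic assertion) $\pi_1(W)$ has a normal subgroup of index $5$ whose image under any homomorphism $\pi_1(W)\to\PU$ fixes a point of $\C\mathbb{P}^2$. Moreover (geometric assertion), $W$ carries no spherical CR structure, whatever the orientation and the underlying contact structure.
\end{Theorem}

\begin{Theorem}
\label{family}
There are infinitely many closed orientable hyperbolic $3$-manifolds which carry no spherical CR structure with discrete holonomy group, and in particular no uniformizable one. More precisely, let $M_m$, for $m$ odd, be the Dehn fillings of the sister of the figure-eight knot complement defined in Section~\ref{sister}, which satisfy:
\[
H_1(M_m,\Z)=\Z/5\oplus\Z/m .
\]
There is an even integer $N\geqslant 2$ such that, for every $k\geqslant1$, the manifold $M_{5+kN}$ is hyperbolic and carries no spherical CR structure with discrete holonomy group.
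\end{Theorem}

A strongly pseudoconvex CR $3$-manifold is called \emph{spherical} when it is locally equivalent to the unit sphere $S^3\subset\C^2$. By Cartan's theorem~\cite{Cartan}, this happens exactly when the curvature of its canonical connection vanishes. Aghasi, Merker and Sabzevari~\cite{AMS} made the criterion effective for a hypersurface of $\C^2$: two explicit functions of the $6$-jet of a graphing function must be zero. The global counterpart of this local test is to decide on which closed $3$-manifolds the curvature can be made to vanish by a suitable choice of CR structure.

The study of this problem goes back to Burns and Shnider~\cite{BS}. Goldman~\cite{Goldman} showed that Euclidean and Sol torus bundles carry no spherical CR structure, Miner~\cite{Miner} classified the structures with amenable holonomy, and Kamishima and Tsuboi~\cite{KT} those invariant under a circle action. None of these obstructions decides the case of a hyperbolic manifold, and there the known results point the other way. Schwartz~\cite{Schwartz1,Schwartz2} found the first closed hyperbolic examples, and then infinitely many. These are \emph{uniformizable}, that is, quotients of an open subset of $S^3$ by a discrete subgroup of $\PU$. Further examples, closed or cusped, are due among others to Deraux and Falbel~\cite{DF}, to Acosta~\cite{Acosta} and to Ma and Xie~\cite{MX}; see~\cite{Kapovich} for a survey. This raises the question: does every closed orientable hyperbolic $3$-manifold carry a spherical CR structure? To the best of our knowledge no counterexample was known, even to the version which asks for a uniformizable structure.

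\begin{Corollary}
The Cartan curvature of every smooth strongly pseudoconvex CR structure on the Weeks manifold is nonzero on some nonempty open set. \qed
\end{Corollary}

The proofs rest on the fact that the relevant representations can be written down completely, by hand. The manifolds in question are fillings of a punctured torus bundle. A representation in $\PU$ that is irreducible on the fiber group has real traces on its generators (Section~\ref{traces}), and it is then governed by one complex number $\omega$ (Section~\ref{normal-form}). For the Weeks manifold the filling condition becomes:
\[
\overline{\omega}\,(\omega^2-\omega+1)=\omega-1,
\]
and each solution forces the invariant Hermitian form to be definite (Section~\ref{filling}).

Several ingredients come from earlier work. The $\mathrm{SL}_3(\C)$-character variety of the figure-eight knot was determined in~\cite{FGKRT,HMP}. Our use of Lawton's coordinates~\cite{Lawton} on the fiber follows Heusener, Mu\~noz and Porti~\cite{HMP}, and the representations of Section~\ref{normal-form}, together with the relations~\eqref{Z}, correspond to their distinguished component. Boundary-unipotent representations of small cusped manifolds, the sister included, were computed in~\cite{FKR}. The decomposition of two-generator groups into involutions is studied in~\cite{Will}. The passage from discreteness to equations in roots of unity is an idea that we take from Parker~\cite{Parker}. For the minimality of the volume of $W$ see~\cite{GMM}, and for the presentation~\eqref{weeks-group} see~\cite[\S9]{CD}.

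We note two limits of the results. We do not know whether infinitely many closed hyperbolic manifolds carry no spherical CR structure at all, and we have not computed the integer $N$.

\section{Spherical CR Structures with Reducible Holonomy}
\label{reducible}

\subsection{Developing map and holonomy}
Let $\langle\cdot,\cdot\rangle$ be a Hermitian form of signature $(2,1)$ on $\C^3$, linear in its first argument. Its null lines form the sphere $S^3\subset\C\mathbb{P}^2$, whose group of CR automorphisms is $\PU$. A spherical CR structure on a connected manifold $M$ is the same as an atlas with values in $S^3$ and transition maps in $\PU$. It has a holonomy homomorphism and a developing map:
\[
\rho\colon\pi_1(M)\to\PU,
\qquad
{\rm dev}\colon\widetilde{M}\to S^3,
\]
the latter being a $\rho$-equivariant local CR diffeomorphism. A uniformizable structure has discrete holonomy group. Some authors also allow antiholomorphic transition maps. This makes no difference here, because all the manifolds in our two theorems have first homology of odd order.

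We call a subgroup of $\PU$ \emph{irreducible} if it preserves no proper nonzero subspace of $\C^3$. The orthogonal of an invariant plane is an invariant line, so a subgroup is reducible exactly when it fixes a point of $\C\mathbb{P}^2$.

\subsection{Irreducibility on hyperbolic manifolds}
We use two published theorems.

\smallskip\noindent$\bullet$
(Miner~\cite{Miner}.) A closed spherical CR $3$-manifold with amenable holonomy group is finitely covered by $S^3$, by $S^1\times S^2$, or by a compact quotient of the Heisenberg group.

\smallskip\noindent$\bullet$
(Schoen~\cite{Schoen}.) The CR automorphism group of a closed strongly pseudoconvex CR manifold other than the standard sphere is a compact Lie group.

\begin{Lemma}
\label{irreducible}
Let $\rho$ be the holonomy of a spherical CR structure on a closed hyperbolic $3$-manifold $M$. Then $\rho(\pi')$ is irreducible for every subgroup $\pi'$ of finite index in $\pi_1(M)$.
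\end{Lemma}

\begin{proof}
After passing to a finite cover, we may suppose that $\pi'=\pi_1(M)$. Assume that the holonomy group preserves a line $\ell\subset\C^3$.

If $\ell$ is negative, the holonomy group preserves a round metric on $S^3$. Its pull-back descends to a metric of constant positive curvature on $M$, so $\pi_1(M)$ is finite, which is false.

If $\ell$ is null, the holonomy group preserves the flag $\ell\subset\ell^\perp$. It is therefore solvable, hence amenable, and Miner's theorem contradicts hyperbolicity.

If $\ell$ is positive, the holonomy group commutes with the circle group acting by $e^{i\theta}$ on $\ell$ and trivially on $\ell^\perp$. The pull-back by ${\rm dev}$ of the generator of this circle descends to a nonzero infinitesimal CR automorphism of $M$. By Schoen's theorem, the automorphism group of $M$ is a compact Lie group of positive dimension, so it contains a circle. But a closed aspherical manifold whose fundamental group has trivial center admits no nontrivial circle action~\cite{CR}.
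\end{proof}

\section{The Sister of the Figure-Eight Knot Complement and its Fillings}
\label{sister}

\subsection{Three involutions and a braid}
Let $E$ be the free product of three groups of order two, with generators $I_1,I_2,I_3$. Let $O=E\rtimes\langle t\rangle$, where $t$ has infinite order and acts by the braid automorphism:
\begin{equation}
\label{braid}
tI_1t^{-1}=I_1I_2I_1,
\qquad
tI_2t^{-1}=I_3,
\qquad
tI_3t^{-1}=I_3I_1I_3 .
\end{equation}
The element $\kappa:=I_1I_2I_3$ commutes with $t$. The words of even length form a free subgroup $F\subset E$, with basis:
\[
a:=I_1I_2,\qquad b:=I_2I_3 .
\]
Conjugation by $I_2$ inverts both $a$ and $b$. Conjugation by $t$ induces on $F$ the automorphism:
\[
\varphi(a)=a^2b,\qquad\varphi(b)=ab .
\]
We put:
\[
s:=tI_2=I_3t,
\qquad
G:=F\rtimes\langle s\rangle\subset O .
\]
Thus, for every word $w=w(a,b)$:
\begin{equation}
\label{monodromy}
s\,w(a^{-1},b^{-1})\,s^{-1}=\varphi(w).
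\end{equation}

\subsection{The bundle and its fillings}
Since $\kappa=ab^{-1}I_2$ and $\varphi(ab^{-1})=a$, the group $G$ contains the two commuting elements:
\[
\tau:=t\kappa=as,
\qquad
\lambda:=\kappa^2=ab^{-1}a^{-1}b .
\]
Conjugation by $\tau$ is an automorphism of $F$ which fixes the commutator $\lambda$, and which acts on $H_1(F,\Z)$ by the matrix:
\[
\Psi=-\begin{pmatrix}2&1\\1&1\end{pmatrix},
\qquad
\det(\Psi-1)=5 .
\]
It is therefore induced by a homeomorphism of the one-holed torus fixing the boundary. The mapping torus has fundamental group $G$ and peripheral subgroup $\langle\tau,\lambda\rangle$. Its interior is the hyperbolic manifold known as the sister of the figure-eight knot complement.

For an odd integer $m\geqslant1$, the element:
\[
t^m\kappa^{-1}=\tau^m\lambda^{-(m+1)/2}
\]
is primitive in the peripheral subgroup. We let $M_m$ be the Dehn filling along it, so that:
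\[
\pi_1(M_m)=G\big/\langle\!\langle\,t^m\kappa^{-1}\rangle\!\rangle,
\qquad
H_1(M_m,\Z)=\Z/5\oplus\Z/m .
\]
The image of $F$ in $\pi_1(M_m)$ is a normal subgroup of index $m$. By Thurston's hyperbolic Dehn surgery theorem~\cite{Thurston}, $M_m$ is hyperbolic for all large $m$.

\begin{Lemma}
\label{tietze}
The substitution $x=b^{-1}$, $y=s$ identifies $\pi_1(M_5)$ with the group~\eqref{weeks-group}.
\end{Lemma}

\begin{proof}
The group $G$ is generated by $a,b,s$, with the two relations:
\[
sbs^{-1}=b^{-1}a^{-1},\qquad sas^{-1}=b^{-1}a^{-2}.
\]
The first one gives $a=yxy^{-1}x$. The second one then becomes:
\[
yxy^{-1}x^2y^{-1}xyx=1,
\]
which is a cyclic permutation of the first relator of~\eqref{weeks-group}.

Next, put $R_n:=t^nI_3t^{-n}$. By~\eqref{braid}, we have $I_2=R_{-1}$, $I_3=R_0$ and $I_1=R_0R_1R_0$. Moreover:
\[
xy=R_0R_{-1}R_0\,t,
\qquad
x^{-1}y=R_{-1}\,t,
\qquad
y=R_0\,t .
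\]
Moving all the factors $t$ to the right, we find:
\[
\aligned
(xy)(xy)(x^{-1}y)\,y\,(x^{-1}y)
&=(R_0R_{-1}R_0)(R_1R_0R_1)\,R_1R_3R_3\;t^5\\
&=I_3I_2I_1\,t^5=\kappa^{-1}t^5 .
\endaligned
\]
The left-hand side is a cyclic permutation of the second relator.
\end{proof}

\section{Trace Equations on the Fiber Group}
\label{traces}

Throughout this section and the next one, we fix a homomorphism:
\[
\rho\colon G\longrightarrow\PU
\quad\text{such that $\rho(F)$ is irreducible.}
\]

\subsection{Lifting}
Choose lifts of $\rho(a)$, $\rho(b)$, $\rho(s)$ in $\SU$. The first two define a representation of $F$, and the relations~\eqref{monodromy} then hold up to a character of $F$ with values in the cube roots of unity. Multiplying the representation of $F$ by another such character changes this defect by its image under $\pm(\Psi-1)$. Since $\Psi-1$ is invertible modulo $3$, the defect can be removed. Hence $\rho$ lifts to $\SU$. We fix a lift, and we denote the matrices by the same letters as the group elements.

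We shall use that $\tr g^{-1}=\overline{\tr g}$ for $g\in{\rm U}(2,1)$, together with the Cayley--Hamilton identity:
\begin{equation}
\label{CH}
g^2=(\tr g)\,g-(\tr g^{-1})+g^{-1}
\qquad\big(g\in{\rm SL}_3(\C)\big).
\end{equation}

\subsection{Two equations}
Put $\alpha:=\tr a$ and $\beta:=\tr b$. Applying~\eqref{monodromy} to the words $w=b,\ ab^{-1},\ a,\ ab$, we obtain:
\begin{equation}
\label{four-traces}
\tr(ab)=\overline{\beta},
\quad
\tr(ab^{-1})=\overline{\alpha},
\quad
\tr(a^2b)=\overline{\alpha},
\quad
\tr\big(a(ab)^2\big)=\beta .
\end{equation}
We expand the last two traces by~\eqref{CH}, with $g=a$ and with $g=ab$ respectively:
\[
\overline{\alpha}=\alpha\overline{\beta}-\overline{\alpha}\beta+\alpha,
\qquad
\beta=\overline{\alpha}\,\overline{\beta}-\alpha\beta+\overline{\beta}.
\]
Equivalently:
\begin{equation}
\label{two-equations}
\alpha\,(1+\overline{\beta})\in\R,
\qquad
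\beta\,(1+\alpha)\in\R .
\end{equation}

\subsection{The character variety of the free group}
We recall the following facts about pairs $(a,b)$ in ${\rm SL}_3(\C)$.

\smallskip\noindent{\bf (L1)}
(Lawton~\cite{Lawton}.) The traces of the eight elements:
\[
a^{\pm1},\quad b^{\pm1},\quad(ab)^{\pm1},\quad(ab^{-1})^{\pm1},
\]
together with $z:=\tr(aba^{-1}b^{-1})$, identify the character variety with a hypersurface $\{z^2-Pz+Q=0\}$ of $\C^9$. Here $P$ and $Q$ are polynomials in the first eight traces, of degrees $4$ and $6$. The only term of degree $4$ in $P$ is $\tr a\,\tr a^{-1}\tr b\,\tr b^{-1}$. The two roots of the equation are the traces of the commutator and of its inverse.

\smallskip\noindent{\bf (L2)}
(Florentino and Lawton~\cite{FL}.) The characters of reducible pairs are singular points of this hypersurface.

\smallskip
Put $\Delta:=P^2-4Q$. The hypersurface has the equation $(2z-P)^2=\Delta$. So {\bf (L2)} implies that $\Delta$ and its differential both vanish at the eight traces of any reducible pair. Above such a point of $\C^8$ there is only one character, and therefore every pair with these eight traces is reducible.

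For a pair in $\SU$, the two roots are complex conjugate, so that:
\begin{equation}
\label{negative}
\Delta=(z-\overline{z})^2\leqslant0 .
\end{equation}

\subsection{Reality of the traces}

\begin{Proposition}
\label{real}
The numbers $\alpha$ and $\beta$ are real.
\end{Proposition}

\begin{proof}
Write $\alpha=\alpha_1+i\alpha_2$ and $\beta=\beta_1+i\beta_2$, and suppose that $(\alpha_2,\beta_2)\neq(0,0)$. The conditions~\eqref{two-equations} read:
\[
(1+\beta_1)\,\alpha_2-\alpha_1\beta_2=0,
\qquad
\beta_1\alpha_2+(1+\alpha_1)\,\beta_2=0 .
\]
The determinant of this linear system in $(\alpha_2,\beta_2)$ must vanish, which means that $(1+2\alpha_1)(1+2\beta_1)=-1$. With $r:=1+2\alpha_1\neq0$, the system becomes $(r\mp1)(\alpha_2-r\beta_2)=0$. Hence, with $v:=\beta_2$:
\begin{equation}
\label{line}
\alpha=\frac{r-1}{2}+i\,rv,
\qquad
\beta=-\,\frac{r+1}{2r}+i\,v .
\end{equation}

For arbitrary real numbers $r\neq0$ and $v$, let $\Delta_r(v)$ be the value of $\Delta$ at the eight traces prescribed by~\eqref{line} and by the first two equalities of~\eqref{four-traces}, the traces of the inverses being the complex conjugates. By {\bf (L1)}, $\Delta_r$ is a polynomial in $v$ of degree $8$, with leading coefficient $r^4$. We shall find all its roots.

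Let $\zeta$ be a primitive fifth root of unity. Put $c:=\zeta+\zeta^{-1}$ and $c':=\zeta^2+\zeta^{-2}$, so that $c+c'=cc'=-1$ and $c^2+c=1$. The real numbers:
\[
p:=1+\frac{r}{c},\qquad q:=1+\frac{c}{r}
\]
satisfy $pq=p+q$. Choose $a_0,b_0\in{\rm SL}_2(\C)$ with $\tr a_0=p$ and $\tr b_0=\tr(a_0b_0)=q$. Then $\tr(a_0b_0^{-1})=pq-q=p$. Consider the reducible pair:
\[
a_\zeta:=\begin{pmatrix}\zeta a_0&0\\0&\zeta^{-2}\end{pmatrix},
\qquad
b_\zeta:=\begin{pmatrix}\zeta^2b_0&0\\0&\zeta\end{pmatrix}.
\]
Its traces are:
\[
\aligned
\tr a_\zeta&=\zeta p+\zeta^{-2},
&\qquad
\tr(a_\zeta b_\zeta^{-1})&=\zeta^{-1}p+\zeta^2=\overline{\tr a_\zeta},\\
\tr b_\zeta&=\zeta^2q+\zeta,
&
\tr(a_\zeta b_\zeta)&=\zeta^{-2}q+\zeta^{-1}=\overline{\tr b_\zeta},
\endaligned
\]
and the four inverses have the conjugate traces. Furthermore:
\[
\aligned
1+2\,{\rm Re}\,\tr a_\zeta&=c\,(p-1)=r,
&\qquad
{\rm Im}\,\tr a_\zeta&=(p-c)\,{\rm Im}\,\zeta=r\,v_\zeta,\\
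1+2\,{\rm Re}\,\tr b_\zeta&=c'(q-1)=-1/r,
&
{\rm Im}\,\tr b_\zeta&=(cq+1)\,{\rm Im}\,\zeta=v_\zeta,
\endaligned
\]
where:
\[
v_\zeta:=\Big(1+c+\frac{c^2}{r}\Big)\,{\rm Im}\,\zeta .
\]
So this pair realizes~\eqref{line} with $v=v_\zeta$. By {\bf (L2)}, $v_\zeta$ is a multiple root of $\Delta_r$.

The four numbers $v_\zeta$ are rational functions of $r$, with four distinct limits as $r\to\infty$. They are therefore distinct for all but finitely many $r$. For these values of $r$, and then by continuity for all real $r\neq0$, we obtain:
\begin{equation}
\label{square}
\boxed{\;\Delta_r(v)=r^4\prod_\zeta\,(v-v_\zeta)^2\;}
\end{equation}
For instance, $\Delta_1(v)=(v^4-5v^2+5)^2$.

Comparing~\eqref{square} with~\eqref{negative}, we see that $v=v_\zeta$ for some $\zeta$. Thus $(a,b)$ has the eight traces of a reducible pair, and it is itself reducible. This contradicts our assumption on $\rho$.
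\end{proof}

\section{Effective Normal Form for the Irreducible Representations}
\label{normal-form}

\subsection{Extension to the involutions}

\begin{Lemma}
\label{extension}
The lifted representation extends to a homomorphism $O\to\SU$, under which $I_1$, $I_2$, $I_3$ have eigenvalues $1,-1,-1$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{real} and~\eqref{four-traces}, the pairs $(a,b)$ and $(a^{-1},b^{-1})$ have the same first eight traces. Their commutators $aba^{-1}b^{-1}$ and $a^{-1}b^{-1}ab$ are conjugate. By {\bf (L1)}, the two pairs have the same character. Being irreducible, they are conjugate: there is $J\in{\rm GL}_3(\C)$ with:
\[
JaJ^{-1}=a^{-1},\qquad JbJ^{-1}=b^{-1}.
\]
By Schur's lemma $J^2$ is scalar, and we may normalize $J$ so that $J^2=1$ and $\det J=1$. The Hermitian form $\langle J\cdot,J\cdot\rangle$ is invariant under $F$, so it is a real multiple of $\langle\cdot,\cdot\rangle$. The factor is $\pm1$ because $J^2=1$, and the signature excludes $-1$. Thus $J\in\SU$.

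Sending $I_1,I_2,I_3$ to $aJ,\ J,\ Jb$ extends the representation from $F$ to $E$. We send $t$ to $sJ$. By~\eqref{monodromy}, this matrix acts on $F$ through $\varphi$. In each relation~\eqref{braid}, the two sides therefore induce the same conjugation on $F$, so they differ by a scalar. Both are involutions of determinant one, so this scalar is $1$.

Finally, $I_1$, $I_2$, $I_3$ are conjugate in $O$, and they do not all act trivially. An involution of determinant one other than the identity has eigenvalues $1,-1,-1$.
\end{proof}

We are free to multiply the matrix $t$ by a scalar of modulus one. This preserves~\eqref{braid} and does not change the homomorphism to $\PU$.

\subsection{The parameter $\omega$}

\begin{Proposition}
\label{normal}
After such a multiplication, there are nonzero complex numbers $\omega,\omega'$ with:
\[
\omega+\omega'=\omega\omega'=:\eta
\]
for which, setting:
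\[
\nu:=\eta/\overline{\eta},\qquad A:=|\omega'|^2,\qquad B:=|\omega|^2,
\]
the following four properties hold.
\begin{itemize}
\smallskip\item[{\bf (i)}]
The minimal polynomial and the characteristic polynomial of $t$ are both equal to:
\[
\chi(X):=X(X-\omega)(X-\omega')-\nu=X^3-\eta X^2+\eta X-\nu .
\]
\item[{\bf (ii)}]
The matrix $\kappa$ and its inverse are given by:
\[
\boxed{\;
\kappa=(\omega-t)(\overline{\omega}'-t^{-1}),
\qquad
\kappa^{-1}=(\omega'-t)(\overline{\omega}-t^{-1})\;}
\]
\item[{\bf (iii)}]
If $B<3$, then $(3-A)(3-B)\leqslant1$.
\smallskip\item[{\bf (iv)}]
If $A<4$, then $a$ is diagonalizable, with eigenvalues $1,\varepsilon,\varepsilon^{-1}$, where $|\varepsilon|=1$ and $A=2+\varepsilon+\varepsilon^{-1}$. The same holds with $b$ and $B$ in place of $a$ and $A$.
\end{itemize}
\end{Proposition}

\begin{proof}
The two eigenspaces of $I_3$ are orthogonal, so its fixed line $\C e$ is not null. We multiply the Hermitian form by a real number, possibly negative, so that $\langle e,e\rangle=2$. The form remains indefinite. Put:
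\[
\omega:=\langle te,e\rangle,
\qquad
f:=t^{-1}e,
\qquad
u:=I_3\,te=(\omega-t)\,e,
\qquad
d:=\langle f,u\rangle .
\]
By~\eqref{braid}, the vectors $u$, $f$, $e$ span the fixed lines of $I_1$, $I_2$, $I_3$. All three have square norm $2$. Hence, for $\xi\in\C^3$:
\[
I_1\xi=\langle\xi,u\rangle u-\xi,
\qquad
I_2\xi=\langle\xi,f\rangle f-\xi,
\qquad
I_3\xi=\langle\xi,e\rangle e-\xi,
\]
and we have $\langle u,e\rangle=\langle e,f\rangle=\omega$.

\smallskip\noindent\emph{Proof of} {\bf (i)}.
The span of the vectors $t^ne$ is invariant under $t$ and $I_3$, which generate $O$. By irreducibility, $e$ is a cyclic vector for $t$.

The first relation~\eqref{braid} says that $tu$ and $I_1f$ span the same line. They have the same norm, so for some $\nu$ of modulus one:
\begin{equation}
\label{tu}
tu=\nu\,I_1f=\nu\,(du-f).
\end{equation}
With $\omega':=\nu d$, this reads $t(t-\omega)(t-\omega')\,e=\nu e$. Since $e$ is cyclic, the minimal and characteristic polynomials of $t$ are $X(X-\omega)(X-\omega')-\nu$. The equality $\tr t^{-1}=\overline{\tr t}$ then gives:
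\[
\omega\omega'=\nu\,(\overline{\omega}+\overline{\omega}').
\]
If $\omega\omega'=0$, it follows that $\omega=\omega'=d=0$. Then $u,f,e$ are pairwise orthogonal and the $I_j$ commute, contrary to irreducibility. So $\mu:=(\omega+\omega')/(\omega\omega')$ is defined and has modulus one. Replacing $t$ by $\mu t$ replaces $(\omega,\omega',\nu)$ by $(\mu\omega,\mu\omega',\mu^3\nu)$. After this replacement, $\omega+\omega'=\omega\omega'=\eta$, and $\nu=\eta/\overline{\eta}$.

\smallskip\noindent\emph{Proof of} {\bf (ii)}.
Using~\eqref{tu}, we compute:
\[
\kappa e=I_1I_2\,e=I_1(\omega f-e)=\omega\nu^{-1}tu-\overline{\omega}\,u+e .
\]
As $\kappa$ commutes with $t$ and $e$ is cyclic:
\[
\kappa=1+(\omega-t)\big(\omega\nu^{-1}t-\overline{\omega}\big).
\]
We substitute $1=\nu^{-1}t(\omega-t)(\omega'-t)$, and then $\eta t-t^2=\eta-\nu t^{-1}$:
\[
\kappa=(\omega-t)\big(\nu^{-1}(\eta t-t^2)-\overline{\omega}\big)
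=(\omega-t)\big(\overline{\eta}-\overline{\omega}-t^{-1}\big).
\]
This is the first formula. The second one follows by taking adjoints.

\smallskip\noindent\emph{Proof of} {\bf (iii)}.
From $\omega(\omega'-1)=\omega'$ and $\omega'(\omega-1)=\omega$, we get:
\begin{equation}
\label{real-parts}
2B\,{\rm Re}\,\omega'=AB+B-A,
\qquad
2A\,{\rm Re}\,\omega=AB+A-B .
\end{equation}
Moreover $|d|^2=A$ and $d=\overline{\eta}/\omega$, so that:
\[
\langle f,u\rangle\langle u,e\rangle\langle e,f\rangle=d\,\omega^2=B\,\overline{\omega}' .
\]
The leading principal minors of the Gram matrix of $(e,f,u)$ are therefore $2$, $4-B$ and:
\[
8-2\,(A+2B)+(AB+B-A)=(3-A)(3-B)-1 .
\]
They cannot all be positive, because the form is indefinite.

\smallskip\noindent\emph{Proof of} {\bf (iv)}.
If $A<4$, the vectors $u$ and $f$ span a positive definite plane. The product $a=I_1I_2$ is the identity on the orthogonal line. On the plane it is unitary, with determinant $1$ and trace $|d|^2-2=A-2$. For $b$, we use $f$ and $e$ instead.
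\end{proof}

\section{The Filling Equation and the Weeks Manifold}
\label{filling}

\subsection{Two polynomial identities}
Suppose now that $\rho$ factors through $\pi_1(M_m)$, with $m\geqslant5$. Then $\kappa$ is the product of $t^m$ by a scalar of modulus one. By Proposition~\ref{normal}, {\bf (i)} and {\bf (ii)}:
\[
t\,(\omega-t)\,\kappa^{-1}=\nu\,(\overline{\omega}-t^{-1}),
\qquad
t\,(\omega'-t)\,\kappa=\nu\,(\overline{\omega}'-t^{-1}).
\]
Consequently, there are scalars $c_1,c_2$ of modulus one such that:
\begin{align}
\label{first-identity}
t^{m-2}\,(\overline{\omega}\,t-1)&=c_1\,(\omega-t),\\
\label{second-identity}
t^{m+2}\,(\omega'-t)&=c_2\,(\overline{\omega}'t-1).
\end{align}

\subsection{The case $m=5$}

\begin{Proposition}
\label{five}
If $\rho\colon G\to\PU$ is irreducible on $F$, then $\rho(t^5\kappa^{-1})\neq1$.
\end{Proposition}

\begin{proof}
Otherwise~\eqref{first-identity} holds with $m=5$. Since $\chi$ is the minimal polynomial of $t$, there is a number $h$ with:
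\[
\overline{\omega}X^4-X^3+c_1X-c_1\omega
=(\overline{\omega}X+h)\,(X^3-\eta X^2+\eta X-\nu).
\]
The coefficient of $X^2$ gives $h=\overline{\omega}$, because $\eta\neq0$. The coefficient of $X^3$ then gives $\overline{\omega}\,(\eta-1)=1$. As $\eta=\omega^2/(\omega-1)$, we arrive at:
\begin{equation}
\label{weeks-equation}
\boxed{\;\overline{\omega}\,(\omega^2-\omega+1)=\omega-1\;}
\end{equation}

If $\omega$ is real, then $\omega^3-\omega^2+1=0$. The only real root of this cubic lies between $-1$ and $0$. Hence $B<1$ and $A=B/|\omega-1|^2<1$.

If $\omega$ is not real, we write~\eqref{weeks-equation} as:
\[
B\omega-B+\overline{\omega}=\omega-1 .
\]
The imaginary part gives $B=2$, and the equation becomes $\omega+\overline{\omega}=1$. Hence $|\omega-1|^2=2$ and $A=1$.

In both cases $B<3$ and $(3-A)(3-B)>1$, which contradicts Proposition~\ref{normal}~{\bf (iii)}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
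By Lemma~\ref{tietze}, a homomorphism $\pi_1(W)\to\PU$ is a homomorphism $\rho$ on $G$ with $\rho(t^5\kappa^{-1})=1$. By Proposition~\ref{five}, the group $\rho(F)$ is reducible, so it fixes a point of $\C\mathbb{P}^2$. The image of $F$ in $\pi_1(W)$ is normal of index $5$, and the algebraic assertion is proved. By Lemma~\ref{irreducible}, no such homomorphism is the holonomy of a spherical CR structure on $W$. \qed

\section{Discrete Holonomies and Roots of Unity}
\label{discrete}

\subsection{The peripheral group is elliptic}

\begin{Lemma}
\label{elliptic}
Suppose that $\rho$ is irreducible on $F$ and factors through $\pi_1(M_m)$, with $m\geqslant5$. Then $t$ has three distinct eigenvalues of modulus one, and $A<4$, $B<4$.
\end{Lemma}

\begin{proof}
The spectrum of $t$ is invariant under $X\mapsto1/\overline{X}$. If the first claim fails, then $\chi$ has either a root $X$ with $|X|>1$, or a multiple root $X$ with $|X|=1$. We show that in both cases:
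\begin{equation}
\label{inequalities}
(m-2)\,|\overline{\omega}X-1|^2\leqslant1-B,
\qquad
(m+2)\,|\omega'-X|^2\leqslant A-1 .
\end{equation}

Suppose first that $R:=|X|^2>1$. For every complex number $\gamma$:
\[
|\gamma-X|^2-|\overline{\gamma}X-1|^2=(R-1)\,(1-|\gamma|^2).
\]
Evaluating~\eqref{first-identity} and~\eqref{second-identity} at the eigenvalue $X$ and taking moduli, we obtain:
\[
\aligned
(R^{m-2}-1)\,|\overline{\omega}X-1|^2&=(R-1)(1-B),\\
(R^{m+2}-1)\,|\omega'-X|^2&=(R-1)(A-1).
\endaligned
\]
Since $R^j-1\geqslant j\,(R-1)$, the inequalities~\eqref{inequalities} follow.

Suppose next that $X$ is a multiple root on the unit circle. The two sides of~\eqref{first-identity}, viewed as polynomials, then have the same value and the same derivative at $X$, and likewise for~\eqref{second-identity}. These values are nonzero, because $\chi(\omega)=\chi(\omega')=-\nu\neq0$. We equate the logarithmic derivatives, using that for $\gamma\neq X$:
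\[
\frac{X}{X-\gamma}-\frac{\overline{\gamma}X}{\overline{\gamma}X-1}
=\frac{1-|\gamma|^2}{|X-\gamma|^2},
\qquad
|X-\gamma|=|\overline{\gamma}X-1| .
\]
This gives~\eqref{inequalities}, with equality signs.

Now~\eqref{inequalities} implies that $|\omega|\leqslant1\leqslant|\omega'|$. Since $m\geqslant5$:
\[
|\overline{\omega}\omega'-1|
\leqslant|\omega|\,|\omega'-X|+|\overline{\omega}X-1|
\leqslant\frac{|\omega'|}{\sqrt7}+\frac{1}{\sqrt3}<|\omega'| .
\]
On the other hand, $\omega'=\omega/(\omega-1)$, so that:
\[
|\overline{\omega}\omega'-1|
=\frac{\big|\,|\omega|^2+1-\omega\,\big|}{|\omega-1|}
\geqslant|\omega'|\,\frac{|\omega|^2+1-|\omega|}{|\omega|}
\geqslant|\omega'| .
\]
This contradiction proves the first claim.

Let $X_1,X_2,X_3$ be the eigenvalues of $t$. Then $\prod_j|\omega-X_j|=|\chi(\omega)|=1$. If $|\omega|\geqslant2$, every factor would be at least $1$, and at most one of them could equal $1$. So $|\omega|<2$. In the same way, $|\omega'|<2$.
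\end{proof}

\subsection{Finiteness of the discrete representations}
A \emph{torsion coset} in $(\C^*)^n$ is the translate of a subtorus by a point of finite order. We use the following theorem of Laurent~\cite{Laurent}: the points of finite order of a closed algebraic subset $Z\subset(\C^*)^n$ lie in a finite union of torsion cosets contained in $Z$.

\begin{Proposition}
\label{finite}
Consider, for all odd $m\geqslant5$, all the homomorphisms $\pi_1(M_m)\to\PU$ that have discrete image and are irreducible on $F$. Their parameters $\omega$ form a finite set $\Sigma$. For each of these homomorphisms, some positive power of $t$ is scalar.
\end{Proposition}

\begin{proof}
By Lemma~\ref{elliptic} and Proposition~\ref{normal}~{\bf (iv)}, the matrices $t$, $a$, $b$ are diagonalizable with eigenvalues of modulus one. The elements $t^2=\tau^2\lambda^{-1}$, $a$ and $b$ belong to $G$. By discreteness, their images in $\PU$ have finite order. This proves the last assertion, and it shows that:
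\[
A=2+\varepsilon_1+\varepsilon_1^{-1},
\qquad
B=2+\varepsilon_2+\varepsilon_2^{-1},
\]
where $\varepsilon_1$ and $\varepsilon_2$ are roots of unity. Likewise, the eigenvalues $x_1,x_2,x_3$ of the matrix $\nu^{-1/3}t$, which has determinant one, are roots of unity. Put:
\[
Y:=x_1+x_2+x_3,
\qquad
Y^*:=x_1^{-1}+x_2^{-1}+x_3^{-1}.
\]
Then $Y^*=\overline{Y}$, $|Y|=|\eta|$ and $Y^3=\eta^3/\nu=AB\,\eta$. Using~\eqref{real-parts}, we obtain:
\begin{equation}
\label{Z}
YY^*=AB,
\qquad
Y^3+(Y^*)^3=AB\,(A+B+2)-A^2-B^2 .
\end{equation}
With $x_3=(x_1x_2)^{-1}$, these two equations define a closed algebraic subset $Z$ of the torus $(\C^*)^4$ with coordinates $(x_1,x_2,\varepsilon_1,\varepsilon_2)$. Each of our homomorphisms gives a point of finite order of $Z$ at which $AB\neq0$.

We claim that no such point lies on a torsion coset of positive dimension contained in $Z$. Otherwise it lies on a nonconstant curve in $Z$ whose coordinates are monomials in a parameter $w\in\C^*$, with coefficients of modulus one. Along this curve, $A$, $B$, $Y$, $Y^*$ are Laurent polynomials in $w$. Neither $A$ nor $B$ is identically zero, and $Y^*=\overline{Y}$ when $|w|=1$.

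If $A$ and $B$ were both constant, then $\varepsilon_1$ and $\varepsilon_2$ would be constant. By~\eqref{Z}, so would $Y$ and $Y^*$, and hence the roots $x_j$ of $X^3-YX^2+Y^*X-1$. The curve would be constant. By the symmetry of~\eqref{Z}, we may therefore assume that $A$ is not constant.

Then $A=(1+\varepsilon_1)^2/\varepsilon_1$ has zeros, and they all lie on the unit circle. At such a zero, the first equation~\eqref{Z} gives $Y=Y^*=0$, and the second one gives $B=0$. So $B$ is not constant either, and by symmetry $A$ and $B$ have the same zeros. The monomials $\varepsilon_1$ and $\varepsilon_2$ thus take the value $-1$ at the same points. This forces $\varepsilon_2=\varepsilon_1^{\pm1}$, that is to say $A=B$.

Now~\eqref{Z} reads $YY^*=A^2$ and $Y^3+(Y^*)^3=2A^3$, whence $Y^3=A^3$. So, for a fixed cube root of unity $\zeta$:
\[
x_1+x_2+x_3=\zeta\,\big(\varepsilon_1+2+\varepsilon_1^{-1}\big).
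\]
The right-hand side involves three distinct powers of $w$, so the three monomials on the left have distinct exponents. Their coefficients have modulus one, whereas the constant term on the right has modulus two. This contradiction proves the claim.

By Laurent's theorem, only finitely many pairs $(A,B)$ occur. Each pair allows at most two values of $\omega$, because $|\omega|^2=B$ and $|\omega-1|^2=B/A$.
\end{proof}

\subsection{Proof of Theorem~\ref{family}}
The minimal polynomial of $t$ depends only on $\omega$. Hence each $\omega\in\Sigma$ determines a least integer $n_\omega\geqslant1$ such that $t^{n_\omega}$ is scalar. Let $N$ be an even common multiple of the finitely many $n_\omega$, large enough for $M_m$ to be hyperbolic for all odd $m>N$.

Let $m=5+kN$ with $k\geqslant1$, and suppose that $M_m$ carries a spherical CR structure whose holonomy $\rho$ has discrete image. By Lemma~\ref{irreducible}, $\rho$ is irreducible on $F$. Its parameter $\omega$ therefore belongs to $\Sigma$, and $t^{kN}$ is scalar. Since $t^m\kappa^{-1}$ is scalar, so is $t^5\kappa^{-1}$. This contradicts Proposition~\ref{five}.

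Finally, the manifolds $M_{5+kN}$ are pairwise non-homeomorphic, because their first homology groups have distinct orders. \qed

\begin{thebibliography}{99}

\bibitem{Acosta}
M.~Acosta, \emph{Spherical CR uniformization of Dehn surgeries of the Whitehead link complement}, Geom. Topol. {\bf 23} (2019).

\bibitem{AMS}
M.~Aghasi, J.~Merker, M.~Sabzevari, \emph{Effective Cartan-Tanaka connections on $\mathcal{C}^6$ strongly pseudoconvex hypersurfaces $M^3\subset\C^2$}, arXiv:1104.1509.

\bibitem{BS}
D.~Burns, S.~Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. {\bf 33} (1976), 223--246.

\bibitem{CD}
D.~Calegari, N.~Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. {\bf 152} (2003), 149--204.

\bibitem{Cartan}
\'E.~Cartan, \emph{Sur la g\'eom\'etrie pseudo-conforme des hypersurfaces de l'espace de deux variables complexes}, Ann. Mat. Pura Appl. {\bf 11} (1932), 17--90.

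\bibitem{CR}
P.~E.~Conner, F.~Raymond, \emph{Actions of compact Lie groups on aspherical manifolds}, in: Topology of Manifolds, Markham, Chicago, 1970, 227--264.

\bibitem{DF}
M.~Deraux, E.~Falbel, \emph{Complex hyperbolic geometry of the figure-eight knot}, Geom. Topol. {\bf 19} (2015), 237--293.

\bibitem{FGKRT}
E.~Falbel, A.~Guilloux, P.-V.~Koseleff, F.~Rouillier, M.~Thistlethwaite, \emph{Character varieties for ${\rm SL}(3,\C)$: the figure eight knot}, Exp. Math. {\bf 25} (2016), 219--235.

\bibitem{FKR}
E.~Falbel, P.-V.~Koseleff, F.~Rouillier, \emph{Representations of fundamental groups of $3$-manifolds into ${\rm PGL}(3,\C)$: exact computations in low complexity}, Geom. Dedicata {\bf 177} (2015), 229--255.

\bibitem{FL}
C.~Florentino, S.~Lawton, \emph{Singularities of free group character varieties}, Pacific J. Math. {\bf 260} (2012), 149--179.

\bibitem{GMM}
D.~Gabai, R.~Meyerhoff, P.~Milley, \emph{Minimum volume cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. {\bf 22} (2009), 1157--1215.

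\bibitem{Goldman}
W.~M.~Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for $3$-manifolds}, Trans. Amer. Math. Soc. {\bf 278} (1983), 573--583.

\bibitem{HMP}
M.~Heusener, V.~Mu\~noz, J.~Porti, \emph{The ${\rm SL}(3,\C)$-character variety of the figure eight knot}, Illinois J. Math. {\bf 60} (2016), 55--98.

\bibitem{KT}
Y.~Kamishima, T.~Tsuboi, \emph{CR-structures on Seifert manifolds}, Invent. Math. {\bf 104} (1991), 149--163.

\bibitem{Kapovich}
M.~Kapovich, \emph{A survey of complex hyperbolic Kleinian groups}, in: In the Tradition of Thurston II, Springer, 2022.

\bibitem{Laurent}
M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. {\bf 78} (1984), 299--327.

\bibitem{Lawton}
S.~Lawton, \emph{Generators, relations and symmetries in pairs of $3\times3$ unimodular matrices}, J. Algebra {\bf 313} (2007), 782--801.

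\bibitem{MX}
J.~Ma, B.~Xie, \emph{Spherical CR uniformizations of a sequence of hyperbolic $3$-manifolds}, arXiv:2608.11571.

\bibitem{Miner}
R.~R.~Miner, \emph{Spherical CR manifolds with amenable holonomy}, Internat. J. Math. {\bf 1} (1990), 479--501.

\bibitem{Parker}
J.~R.~Parker, \emph{Unfaithful complex hyperbolic triangle groups, I: Involutions}, Pacific J. Math. {\bf 238} (2008), 145--169.

\bibitem{Schoen}
R.~Schoen, \emph{On the conformal and CR automorphism groups}, Geom. Funct. Anal. {\bf 5} (1995), 464--481.

\bibitem{Schwartz1}
R.~E.~Schwartz, \emph{Real hyperbolic on the outside, complex hyperbolic on the inside}, Invent. Math. {\bf 151} (2003), 221--295.

\bibitem{Schwartz2}
R.~E.~Schwartz, \emph{Spherical CR Geometry and Dehn Surgery}, Ann. of Math. Studies {\bf 165}, Princeton University Press, 2007.

\bibitem{Thurston}
W.~P.~Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1979.

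\bibitem{Will}
P.~Will, \emph{Traces, cross-ratios and $2$-generator subgroups of ${\rm SU}(2,1)$}, Canad. J. Math. {\bf 61} (2009), 1407--1436.

\end{thebibliography}

\end{document}
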